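\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{dfn}{Definition}

\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbb}
\newcommand{\ep}{\epsilon}
\newcommand{\T}{\mc{T}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Mod}{\operatorname{Mod}}

\begin{document}

\title{Small eigenvalues on one-forms of random 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $j$-th eigenvalue of the Laplacian on coexact one-forms of a random closed 3-manifold $M$ of Heegaard genus $g$ lies between two positive powers of $j/\vol(M)$. The lower bound comes from an inequality for all closed oriented hyperbolic 3-manifolds: up to a polynomial factor, the coexact spectrum is bounded from below by the combinatorial spectrum of any triangulation.
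\end{abstract}

\maketitle

\section{Introduction}

By Mostow rigidity, the spectrum of the Hodge Laplacian of a closed oriented hyperbolic 3-manifold $M$ is a topological invariant, and one would like to read it off from a combinatorial description of $M$. The positive spectrum in all degrees is made up of two sequences: the eigenvalues $\lambda_j(M)$ on functions, and the eigenvalues
\[
0<\lambda_1^*(M)\le\lambda_2^*(M)\le\cdots
\]
on {\em coexact one-forms}.

The purpose of this article is to estimate the second sequence for the {\em random Heegaard splittings} of Dunfield and Thurston \cite{DT}. Let $\Sigma$ be the boundary of a handlebody $H_g$ of genus $g\ge2$. Let $\mu$ be a symmetric probability measure on the mapping class group $\Mod(\Sigma)$ whose support is a finite generating set, and let $f_n=s_1\cdots s_n$ be the associated random walk. Gluing two copies of $H_g$ by $f_n$ gives a manifold $M_n$. With probability tending to one, $M_n$ is hyperbolic \cite{Ma10} and its volume is comparable to $n$. Hamenst\"adt and Viaggi \cite{HV} proved that $\lambda_1(M_n)$ is at most a constant times $\vol(M_n)^{-2}$, which matches the general lower bound of Schoen \cite{Sc}.

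The coexact spectrum is much less understood. It governs the growth of torsion homology \cite{BSV}, stable commutator length \cite{LS}, and the existence of irreducible solutions of the Seiberg--Witten equations \cite{LL}. Schoen's bound has no counterpart for it. Even if the injectivity radius is bounded from below, $\lambda_1^*$ can be exponentially small in the volume, as shown by Rudd \cite{Ru}. It can also stay bounded away from zero along a sequence of manifolds of bounded rank and diverging volume, as shown by Abdurrahman, Adve, Giri, Lowe and Zung \cite{AAGLZ}. We prove that neither behavior is typical.

\begin{theo}\label{main}
There are numbers $0<c<C$ depending only on $\mu$ with the following property. For every $\ep>0$ there is $K>1$ such that for all large $n$, with probability at least $1-\ep$,
\[
K^{-1}\Bigl(\frac jn\Bigr)^{C}\le\lambda_j^*(M_n)\le K\Bigl(\frac jn\Bigr)^{c}\qquad\text{for all }1\le j\le n .
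\]
\end{theo}

In particular, after adjusting the exponents, $\vol(M_n)^{-C}\le\lambda_1^*(M_n)\le\vol(M_n)^{-c}$ with probability tending to one. Theorem \ref{main} also yields the property of having {\em few small eigenvalues}. This is the unproved spectral hypothesis in the work of Bergeron, \c{S}eng\"un and Venkatesh \cite{BSV} on torsion in congruence covers.

\begin{coro}\label{few}
For every $\ep>0$ there is $\eta>0$ such that for all large $n$, with probability at least $1-\ep$,
\[
\sum_{\lambda_j^*(M_n)\le\eta}|\log\lambda_j^*(M_n)|\le\ep n .
\]
\end{coro}

The two exponents in Theorem \ref{main} do not match, and we do not know whether $\log\lambda_1^*(M_n)/\log n$ converges. In contrast to the case of functions, however, there is no exponent which works for all random walks.

\begin{theo}\label{nonuniversal}
For every $g\ge2$ and $A>0$ there is a measure $\mu$ as above such that $\lambda_1^*(M_n)\le n^{-A}$ with probability tending to one.
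\end{theo}

Our main tool applies to every closed oriented hyperbolic 3-manifold. For a triangulation $T$ let $\val(T)$ be the largest number of tetrahedra around an edge. Let $\nu_1(T)\le\nu_2(T)\le\cdots$ be the positive eigenvalues of $d_T^*d_T$, where $d_T:C^1(T;\mb R)\to C^2(T;\mb R)$ is the coboundary operator and cochains carry the standard $\ell^2$-norm. Let $\mc R(M)$ be the sum of the radii of the Margulis tubes of $M$.

\begin{theo}\label{comparison}
There is a universal constant $c>0$ with the following property. Let $M$ be a closed oriented hyperbolic 3-manifold. Let $T$ be a triangulation with $N$ tetrahedra of $M$, or of any closed oriented 3-manifold which maps to $M$ with degree one. Then, whenever $\nu_j(T)$ is defined,
\[
\lambda^*_{6j-5}(M)\ge c\,\Bigl(\frac{j}{N+\mc R(M)}\Bigr)^{6}\,\frac{\nu_j(T)}{\val(T)} .
\]
\end{theo}

No compatibility between $T$ and the metric is required. In this sense Theorem \ref{comparison} is a spectral version of the inequality $\vol(M)\le v_3N$ of Gromov and Thurston. If $T$ triangulates $M$ itself, then $M$ has $O(N)$ tubes, and its diameter is $O(N)$ by White \cite{Wh}. Hence
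\[
\lambda_1^*(M)\ge c'\,N^{-13}\,\nu_1(T)
\]
for a universal constant $c'>0$, and the right hand side is purely combinatorial.

The closest earlier results are those of Lipnowski and Stern \cite{LS} and of Rudd \cite{Ru}. They bound $\lambda_1^*$ from below by the stable isoperimetric constant, using triangulations adapted to the hyperbolic metric, and their constants depend on the injectivity radius.

\subsection*{Strategy of the proof}
The numbers $(\lambda_j^*)^{-1/2}$ are the singular values of Arnold's helicity form on exact two-forms. We evaluate this form on a straightened triangulation. The result is the combinatorial linking form of $T$, up to a bounded error for each tetrahedron. Computations of this kind are familiar from bounded cohomology, see \cite{BG}, \cite{Mar}. The error is controlled by the supremum norm, so we first push the eigenforms out of the Margulis tubes. Dodziuk and McGowan \cite{DM} observed that tubes carry small eigenvalues, and this is why $\mc R(M)$ appears.

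For $M_n$ we use a triangulation with one layer for each step of the walk. Its spectrum is controlled by the action of the walk on $H^1(\Sigma)$. The idea that hyperbolicity of this action produces a spectral gap is due to \cite{AAGLZ}, and the underlying Mayer--Vietoris argument goes back to McGowan \cite{Mc}. In our situation the action is only non-uniformly hyperbolic, and large deviation estimates measure how often hyperbolicity fails. The upper bound is obtained from subwords which backtrack in homology but not in Teichm\"uller space.

\subsection*{Organization of the article}
Sections \ref{helicity} and \ref{tubes} contain the proof of Theorem \ref{comparison}. In Section \ref{random} we estimate the combinatorial spectrum of a random Heegaard splitting. In Section \ref{geometric} we use the model metric of \cite{HV} to bound $\mc R(M_n)$ and to construct test forms, and we complete the proofs.

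\section{Helicity and straight triangulations}\label{helicity}

In this section and the next, $M$ is a closed oriented hyperbolic 3-manifold, and $C$ denotes a universal constant which may change from line to line.

\subsection{Helicity}
For exact two-forms $\omega=d\alpha$ and $\omega'$ define
\[
\mc H(\omega,\omega')=\int_M\alpha\wedge\omega' .
\]
By Stokes' theorem this is symmetric and independent of the choice of $\alpha$.

On coexact one-forms the Laplacian is the square of the self-adjoint operator $*d$. Thus there is a basis of eigenforms with $*d\alpha_i=\pm(\lambda_i^*)^{1/2}\alpha_i$. Normalize them so that the forms $\phi_i=d\alpha_i$ are orthonormal in $L^2$. Then $\Delta\phi_i=\lambda_i^*\phi_i$, the $\phi_i$ are pairwise orthogonal for $\mc H$, and
\begin{equation}\label{diag}
\mc H(\phi_i,\phi_i)=\pm(\lambda_i^*)^{-1/2}.
\end{equation}

We regard a finite system $\omega=(\omega_1,\dots,\omega_m)$ of forms as a form with values in $\mb R^m$, with pointwise norm given by $|\omega|^2=\sum_i|\omega_i|^2$.

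\subsection{Straight simplices}
Let $T$ and $N$ be as in Theorem \ref{comparison}. Order the vertices of $T$ and straighten the given map to $M$. The fundamental class of $M$ is then represented by a cycle $\sum\pm\sigma$ of $N$ straight simplices. A straight triangle has area at most $\pi$, and a straight tetrahedron has volume at most $v_3$, whatever the lengths of the edges. In particular $\vol(M)\le v_3N$.

\begin{pro}\label{straight}
There is a subspace of codimension at most $j-1$ in the space of smooth exact two-forms on $M$ such that every system $\omega=(\omega_1,\dots,\omega_m)$ in this subspace satisfies
\[
\sum_i|\mc H(\omega_i,\omega_i)|\le CN\Bigl(\frac{\val(T)}{\nu_j(T)}\Bigr)^{1/2}\sup_M|\omega|^2 .
\]
\end{pro}

\begin{proof}
We begin with a single form $\omega=d\alpha$. Integration over straight edges and triangles turns $\alpha$ and $\omega$ into cochains $b$ and $z=d_Tb$.

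Lift the forms to $\mb H^3$. For $x\in\mb H^3$ put $u_x(y)=\int_{[x,y]}\alpha$. Then $\alpha=du_x+P_x\omega$, where $P_x\omega$ is the primitive of $\omega$ obtained by integrating along the geodesics issuing from $x$. Since $\int_0^r\sinh s\,ds\le\sinh r$, we have $|P_x\omega|\le\sup|\omega|$. For a straight triangle $\tau$ with first vertex $x$ put $I(\tau)=\int_\tau u_x\,\omega$. This is invariant under the deck group.

Let $\sigma=[x_0,x_1,x_2,x_3]$ be a lifted straight tetrahedron, and put $\tau_0=[x_1,x_2,x_3]$. The other three faces of $\sigma$ have first vertex $x_0$. Stokes' theorem gives
\[
\int_\sigma\alpha\wedge\omega=\int_\sigma P_{x_0}\omega\wedge\omega+I(\partial\sigma)+\int_{\tau_0}(u_{x_0}-u_{x_1})\,\omega .
\]
Applied to the triangle $[x_0,x_1,y]$, it also gives
\[
u_{x_0}(y)-u_{x_1}(y)=b([x_0,x_1])-\int_{[x_0,x_1,y]}\omega .
\]
Now sum over the fundamental cycle. The terms $I(\partial\sigma)$ cancel, and we obtain
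\begin{equation}\label{cup}
\mc H(\omega,\omega)=\langle b\cup z,[T]\rangle+\sum_\sigma\pm\kappa_\sigma(\omega),
\end{equation}
where
\[
\kappa_\sigma(\omega)=\int_\sigma P_{x_0}\omega\wedge\omega-\int_{y\in\tau_0}\Bigl(\int_{[x_0,x_1,y]}\omega\Bigr)\,\omega(y).
\]

As $z$ is a coboundary, the first term in \eqref{cup} is unchanged if we replace $b$ by any other primitive of $z$. We impose the $j-1$ linear conditions that $z$ be orthogonal to the images under $d_T$ of the first $j-1$ eigenvectors. Then there is a primitive with $\|b\|\le\nu_j(T)^{-1/2}\|z\|$. An edge lies in at most $\val(T)$ tetrahedra and a triangle lies in two. Therefore
\[
|\langle b\cup z,[T]\rangle|\le(2\val(T))^{1/2}\|b\|\,\|z\|\le\bigl(2\val(T)/\nu_j(T)\bigr)^{1/2}\|z\|^2 .
\]

For a system $\omega$, the bounds on areas and volumes together with the inequalities of Minkowski and Cauchy--Schwarz give
\[
\sum_i\|z_i\|^2\le 2\pi^2N\sup|\omega|^2,\qquad\sum_i|\kappa_\sigma(\omega_i)|\le C\sup|\omega|^2 .
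\]
Since $\nu_j(T)\le\|d_T\|^2\le3\val(T)$, the proposition follows.
\end{proof}

\section{Margulis tubes}\label{tubes}

An eigenform can be very large near a short geodesic. The goal of this section is to replace it by a bounded form without changing its helicity too much.

Fix a Margulis constant. From now on a {\em tube} is a component of the thin part whose radius $R$ is at least $2$. Outside the tubes, the injectivity radius is bounded from below by a universal constant. In cylindrical coordinates the metric of a tube is
\[
dr^2+\sinh^2r\,d\varphi^2+\cosh^2r\,dt^2 ,
\]
and translations in $\varphi$ and $t$ define an isometric action of a torus. We call $D=R-r$ the {\em depth}.

Let $A$ be the area of the boundary of the tube. The systole of this flat torus is bounded from below. Hence $A\ge1/C$, and its diameter is at most $CA$. The torus of depth $D$ has area at most $CAe^{-2D}$, and the volume of the tube is at least $A/C$.

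\subsection{Pointwise bounds}
Let $E$ be the span of the forms $\phi_i$ with $\lambda_i^*\le1$. For a form $\omega$ on a tube, let $\bar\omega$ be its average over the torus action.

\begin{lem}\label{pointwise}
Let $\omega=(\omega_1,\dots,\omega_m)$ be an orthonormal system in $E$. Then $|\omega|\le C$ outside the tubes. In a tube we have
\[
|\omega|\le C\bigl(e^{D/2}+e^{D}A^{-1/2}\bigr),\qquad|\omega-\bar\omega|\le Ce^{D/2}.
\]
\end{lem}

\begin{proof}
For $y\in M$ let $k(y)$ be the number of deck transformations which move a lift of $y$ by at most $2$. This bounds the multiplicity of the projection to $M$ of the unit ball about that lift. The Laplacian has norm at most one on $E$. Thus interior elliptic estimates in $\mb H^3$ give $|\phi|^2+|\nabla\phi|^2\le Ck(y)\|\phi\|^2$ at $y$ for all $\phi\in E$. By Bessel's inequality,
\[
|\omega|^2+|\nabla\omega|^2\le Ck(y).
\]
We have $k(y)\le C$ outside the tubes and at depth at most $2$.

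If $D>2$, then the transformations counted by $k(y)$ preserve the lifted tube. Their translation lengths and rotation angles are at most $Ce^{-r}$. So they correspond to vectors of length at most $Ce^D$ in the lattice of the boundary torus. This lattice has covolume $A$ and its systole is bounded from below. Therefore $k(y)\le C(e^D+e^{2D}/A)$, which gives the first estimate.

If $e^D\le A$, then $e^DA^{-1/2}\le e^{D/2}$, and the second estimate follows from the first. Suppose that $e^D>A$. Every element of the torus is the time one map of a Killing field $Z$ whose norm on the boundary is at most $CA$. At depth $D$ we have $|Z|+|\nabla Z|\le CAe^{-D}$. So the Lie derivative of $\omega$ along $Z$ has norm at most
\[
CAe^{-D}\cdot e^DA^{-1/2}\le Ce^{D/2}.
\]
Integrating along the flow and averaging over the torus proves the lemma.
\end{proof}

\subsection{Clearing the tubes}

\begin{pro}\label{clearing}
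For every $\rho\ge1$ there are a subspace $E_0\subset E$ of codimension at most $2\mc R(M)/\rho$ and a linear map $\omega\mapsto\eta$ from $E_0$ to smooth one-forms with the following property. For every orthonormal system $\omega$ in $E_0$, the system $\omega'=\omega-d\eta$ satisfies
\[
\sup_M|\omega'|\le C\rho,\qquad\int_M|\eta|\,(|\omega|+|\omega'|)\le C\rho^2\bigl(\vol(M)+\mc R(M)\bigr).
\]
\end{pro}

\begin{proof}
On a tube let $P\omega=\int_0^r\iota_{\partial_r}\omega\,ds$ be the homotopy operator for the radial retraction onto the core. The core is one-dimensional, so $dP\omega=\omega$. For $s\le r$ both $\sinh s/\sinh r$ and $\cosh s/\cosh r$ are at most $2e^{s-r}$. Thus along each radial segment
\begin{equation}\label{radial}
|P\omega|(r)\le2\int_0^re^{s-r}|\omega|(s)\,ds .
\end{equation}
Applied to $\omega-\bar\omega$, this and Lemma \ref{pointwise} give $|P(\omega-\bar\omega)|\le Ce^{D/2}$.

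The form $P\bar\omega$ can be written as $F(r)\,d\varphi+G(r)\,dt$. Define $E_0$ by requiring that, in every tube, $F$ and $G$ vanish at all positive multiples of $\rho$ which do not exceed $R$. These are at most $2\mc R(M)/\rho$ linear conditions. For forms in $E_0$, the integral defining $P\bar\omega$ may be started at the last multiple of $\rho$ before $r$. So in \eqref{radial} for $\bar\omega$ we only have to integrate over an interval of length at most $\rho$. The first estimate of Lemma \ref{pointwise} also holds for $\bar\omega$, and we obtain
\[
|P\omega|\le C\rho\,\bigl(e^{D/2}+e^DA^{-1/2}\bigr).
\]

Let $\chi$ be a function of the depth with bounded derivative which vanishes near $D=0$ and equals one for $D\ge1$. Put $\eta=\chi P\omega$ on each tube and $\eta=0$ elsewhere. On a tube,
\[
\omega'=(1-\chi)\omega-d\chi\wedge P\omega .
\]
This vanishes for $D\ge1$ and is bounded by $C\rho$ for $D\le1$. Finally, the contribution of a tube to the integral in the proposition is at most
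\[
C\rho^2\int_0^R\bigl(e^D+e^{2D}/A\bigr)Ae^{-2D}\,dD\le C\rho^2(A+R).
\]
Summing over the tubes completes the proof.
\end{proof}

\subsection{The proof of Theorem \ref{comparison}}
Put $L=N+\mc R(M)$ and $\lambda=\lambda^*_{6j-5}(M)$. There are $2N$ triangles, so $j\le2N$. As $\nu_j(T)\le3\val(T)$, we may assume that $\lambda\le1$.

Among the first $6j-5$ forms $\phi_i$ there are $3j-2$ for which the sign in \eqref{diag} is the same. Let $E_1\subset E$ be their span. Then $|\mc H(\phi,\phi)|\ge\lambda^{-1/2}\|\phi\|^2$ for all $\phi\in E_1$.

Apply Proposition \ref{clearing} with $\rho=1+2\mc R(M)/j\le2L/j$. The codimension of $E_0$ is then at most $j-1$. Requiring that $\omega'=\omega-d\eta$ lie in the subspace of Proposition \ref{straight} imposes at most $j-1$ further linear conditions. So there is an orthonormal system $\omega=(\omega_1,\dots,\omega_j)$ in $E_1\cap E_0$ which satisfies all of them. We have
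\[
\mc H(\omega_i,\omega_i)=\mc H(\omega_i',\omega_i')+\int_M\eta_i\wedge(\omega_i+\omega_i').
\]
The two propositions and the inequality $\vol(M)\le v_3N$ now yield
\[
j\lambda^{-1/2}\le\sum_i|\mc H(\omega_i,\omega_i)|\le C\rho^2L\Bigl(\frac{\val(T)}{\nu_j(T)}\Bigr)^{1/2}.
\]
As $\rho\le 2L/j$, this is the assertion.\qed

\section{Random Heegaard splittings}\label{random}

In this section we construct a triangulation of $M_n$ and estimate its spectrum. Hyperbolic geometry plays no role here.

\begin{center}
\begin{minipage}{.85\linewidth}
{\bf Standing assumptions}. From now on $\mu$ is fixed. The letters $c,C$ denote positive constants which depend only on $\mu$. The letter $K$ denotes a constant which may also depend on the error probability $\ep$. All of them may change from line to line.
\end{minipage}
\end{center}

\subsection{Random symplectic matrices}
Fix a Euclidean norm on $H=H^1(\Sigma;\mb R)$ which is compatible with the cup product. The {\em angle} between two Lagrangian subspaces is the smallest angle between nonzero vectors contained in them. Let $A_m$ be a product of $m$ independent matrices $s^*$, where $s$ has law $\mu$.

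\begin{lem}\label{matrices}
For all Lagrangians $L,L'\subset H$ and all $1\le l\le m$ the following holds.
\begin{enumerate}
\item With probability at least $1-Ce^{-cm}$ we have $|A_mx|\ge e^{cm}|x|$ for all $x\in L$.
\item With probability at least $1-Ce^{-cl}$ the angle between $A_mL$ and $L'$ is at least $e^{-l}$.
\end{enumerate}
\end{lem}

\begin{proof}
The matrices $s^*$ generate ${\rm Sp}(2g,\mb Z)$ as a semigroup, and this group is Zariski dense. We use the following facts from \cite[Chapters 10, 13 and 14]{BQ}. The Lyapunov exponents $\chi_1>\dots>\chi_{2g}$ are distinct, so that $\chi_g=-\chi_{g+1}>0$. In every irreducible algebraic representation of the symplectic group, $\frac1m\log\|A_m\|$ and $\frac1m\log|A_mw|$ deviate from the top exponent by more than a given amount with exponentially small probability. Moreover, the probability that $|\psi(A_mw)|\le e^{-m/2}|A_mw|$ is exponentially small. These estimates are uniform in the unit vector $w$ and the unit linear form $\psi$.

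The unit Pl\"ucker vector $w$ of $L$ lies in the primitive part of $\Lambda^gH$. This is an irreducible representation with top exponent $\chi_1+\dots+\chi_g$. The smallest singular value of $A_m|_L$ is at least $|A_mw|/\|\Lambda^{g-1}A_m\|$. Since $\chi_g>0$, this gives (1).

Let $w'$ be the unit Pl\"ucker vector of $L'$. The linear form $\psi=\,\cdot\wedge w'$ has norm one on the primitive part, and $|\psi(A_mw)|/|A_mw|$ is at most the angle between $A_mL$ and $L'$. Condition on the $m-l$ factors which act first, and apply the last estimate to the remaining $l$ factors. This gives (2).
\end{proof}

\subsection{Layered triangulations}
Fix a triangulation of $\Sigma$ and extend it to $H_g$. For each $s$ in the support of $\mu$, fix a triangulation of $\Sigma\times[0,1]$ which restricts to the given one on the bottom and to its image under $s$ on the top. Stacking these gives a triangulation $T_n$ of $M_n$ with at most $Cn$ tetrahedra and $\val(T_n)\le C$.

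The triangulation consists of blocks $B_0,\dots,B_{n+1}$, of which the first and the last are handlebodies. The blocks $B_t$ and $B_{t+1}$ meet in a surface $\Sigma_t$. We identify every $H^1(\Sigma_t;\mb R)$ with $H$ by means of the product structure. The natural norm on the cohomology of $\Sigma_t$ is then $|x|_t=|f_t^*x|$.

Let $L_-,L_+\subset H$ be the Lagrangians of classes which extend over $B_0$ and $B_{n+1}$, respectively. They are transverse if and only if $M_n$ is a rational homology sphere.

\begin{pro}\label{layered}
For every $\ep>0$ and all large $n$, with probability at least $1-\ep$, the manifold $M_n$ is a rational homology sphere and
\[
\nu_j(T_n)\ge K^{-1}(j/n)^C\qquad\text{for all }1\le j\le n .
\]
\end{pro}

\begin{proof}
Let $c_0$ be the constant in the expansion rate of Lemma \ref{matrices}(1). Call $t\in\{0,\dots,n\}$ {\em $l$-regular} if the following holds.
\begin{itemize}
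\item The angle between $L_-$ and $L_+$ for the norm $|\cdot|_t$ is at least $e^{-l}$.
\item $|x|_s\le e^{-c_0|t-s|}|x|_t$ for all $x\in L_-$ and $s\le t-l$, and also for all $x\in L_+$ and $s\ge t+l$.
\end{itemize}
The Lagrangian $f_s^*L_-$ depends only on the first $s$ increments of the walk, and $f_s^*L_+$ depends only on the remaining ones. Recall also that $\mu$ is symmetric. So Lemma \ref{matrices} shows that, for $l\le n/2$, a given $t$ fails to be $l$-regular with probability at most $Ce^{-cl}$. Here part (2) is applied on the longer side of $t$.

Let $S_l$ be the set of $t$ which are not $l$-regular. By Markov's inequality and summation over $l$, with probability at least $1-\ep$ we have
\begin{equation}\label{irregular}
|S_l|\le Kne^{-cl}\qquad\text{for all }1\le l\le n/2 .
\end{equation}
Assume this from now on. Then $S_l$ is empty for $l=\lfloor n/2\rfloor$, and so $L_-$ and $L_+$ are transverse.

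Let $z$ be a 2-coboundary on $T_n$. There are only finitely many types of blocks. Hence on each block we can choose, linearly in $z$, a primitive $b_t$ of $z|_{B_t}$ with $\|b_t\|\le C\|z|_{B_t}\|$. The restriction of $b_{t+1}-b_t$ to $\Sigma_t$ is a cocycle. Its class $y_t\in H$ satisfies $\sum_t|y_t|_t^2\le C\|z\|^2$.

Impose the $2g|S_l|$ linear conditions that $y_t=0$ for $t\in S_l$. Write $y_t=y_t^-+y_t^+$ with $y_t^\pm\in L_\pm$, and put
\[
x_s=\sum_{t\ge s}y_t^--\sum_{t<s}y_t^+\qquad(0\le s\le n+1).
\]
Then $x_0\in L_-$, $x_{n+1}\in L_+$ and $x_{t+1}-x_t=-y_t$. If $t$ is $l$-regular, then $|y_t^\pm|_t\le Ce^l|y_t|_t$. Furthermore, consecutive norms $|\cdot|_s$ differ by a bounded factor. With the convention $|\cdot|_{n+1}=|\cdot|_n$, it follows that
\[
|x_s|_s\le Ce^{Cl}\sum_te^{-c_0|t-s|}|y_t|_t .
\]
By Young's inequality, $\sum_s|x_s|_s^2\le Ce^{Cl}\|z\|^2$.

Add to $b_s$ a cocycle on $B_s$ which represents $x_s$ and has norm at most $C|x_s|_s$. The new primitives on $B_t$ and $B_{t+1}$ differ on $\Sigma_t$ by the coboundary of a 0-cochain, whose norm is controlled by theirs. Extend this 0-cochain by zero to $B_{t+1}$ and subtract its coboundary. This does not affect $\Sigma_{t+1}$. The result is a global primitive of $z$ of norm at most $Ce^{Cl}\|z\|$.

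By the min-max principle, $\nu_j(T_n)\ge ce^{-Cl}$ whenever $j>2g|S_l|$. By \eqref{irregular} this condition holds for some $l\le C\log(Kn/j)$, and the proposition follows.
\end{proof}

\section{Geometric control of random hyperbolic 3-manifolds}\label{geometric}

Two tasks remain: to show that $\mc R(M_n)$ grows at most linearly, and to construct test forms. Both are carried out with the model metric of \cite{HV}.

\subsection{The model metric}
We first state the results which we use. Let $\T$ be the Teichm\"uller space of $\Sigma$ and let $\T_\delta$ be its $\delta$-thick part. Let $(\mc C,d)$ be the curve graph, $\mc D\subset\mc C$ the set of curves bounding disks in $H_g$, and $\Upsilon:\T\to\mc C$ the systole map. Recall that $\mc C$ is hyperbolic, that $\mc D$ is quasi-convex, and that $\Upsilon$ maps geodesics to uniform unparametrized quasi-geodesics. We write $Q(Y,Y')$ and $H(X)$ for the quasi-fuchsian manifold and the convex cocompact handlebody with the indicated conformal boundaries.

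\begin{thm}[\cite{HV}, \cite{HJ}]\label{model}
For every $\delta>0$ there is $h>0$ with the following property. Let $f\in\Mod(\Sigma)$, and let $Y<X<X'<Y'$ be points on a Teichm\"uller geodesic such that $[Y,X]$ and $[X',Y']$ have length $h$ and lie in $\T_\delta$. Suppose that $d(\Upsilon Y,\Upsilon Y')\ge h$, that
\begin{equation}\label{relative}
d(\mc D,\Upsilon Y)+d(\Upsilon Y,\Upsilon X)\le d(\mc D,\Upsilon X)+1/\delta ,
\end{equation}
and that \eqref{relative} also holds for $f\mc D,Y',X'$. Then the hyperbolic metric on $H_g\cup_fH_g$ is $2$-bilipschitz to a model metric made of the following parts:
\begin{itemize}
\item two handlebodies cut from the convex cores of $H(X)$ and $H(f^{-1}X')$;
\item a piece $Q_0\simeq\Sigma\times[0,1]$ of the convex core of $Q(Y,Y')$, whose boundary components lie within bounded distance of those of the core;
\item two gluing regions of bounded diameter on which the injectivity radius is bounded from below.
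\end{itemize}
The bounds depend only on $\delta$ and $g$.
\end{thm}

The model metric is provided by the gluing theorem in Section 5 of \cite{HV}. Its curvature equals $-1$ outside the gluing regions. The gluing maps arise from geometric convergence, so in these regions the curvature tensor can be made arbitrarily $C^2$-close to the hyperbolic one. Such a metric is $2$-bilipschitz to a hyperbolic metric by the stability theorem of Hamenst\"adt and J\"ackel \cite{HJ}, which extends work of Tian. For random splittings, bilipschitz control was first obtained by Feller, Sisto and Viaggi \cite{FSV}.

We also need the following known facts. In (a) and (b) the constants depend on $\delta$ and $g$.

\smallskip\noindent
(a) {\em Product regions} (\cite[Sections 5.2 and 6.1]{HV}; see also the bilipschitz model of \cite{Mi}, \cite{BCM}). There are $R_0,B>0$ with the following property. Let $Z_1<\dots<Z_m$ be the midpoints of disjoint subsegments of $[Y,Y']$ of length $2R_0$ which lie in $\T_\delta$. Then the convex core of $Q(Y,Y')$ contains disjoint product regions $V_1<\dots<V_m$ such that $V_i$ is $B$-bilipschitz to $Z_i\times[0,1]$, compatibly with the markings. The distance from $V_i$ to the boundary of the core is at least $d(\Upsilon Z_i,\{\Upsilon Y,\Upsilon Y'\})/B-B$.

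\smallskip\noindent
(b) {\em Short geodesics}. Let $Y,Y'\in\T_\delta$, and let $m$ be the distance in the marking graph between short markings for $Y$ and $Y'$. There are $\ell_0,B>0$ such that $\sum\ell^{-1/2}\le B(m+1)$, where the sum is over the lengths $\ell<\ell_0$ of primitive closed geodesics in $Q(Y,Y')$.

Indeed, by the Length Bound Theorem \cite{BCM} such a geodesic is a vertex of the hierarchy, and $\ell^{-1/2}$ is at most a constant times the modulus of its meridian coefficient. By \cite[Section 9]{Mi} and the distance formula \cite{MM}, the sum of these moduli is at most a constant times $m+1$.

\smallskip\noindent
(c) {\em Fellow traveling} (\cite[Section 6.3]{HV}, \cite{Ra}). Let $\zeta$ be a geodesic segment in $\T_\delta$ such that $\Upsilon\zeta$ lies in a bounded neighborhood of $\Upsilon\gamma$ for a Teichm\"uller geodesic $\gamma$. Then, after removing pieces of bounded length at its ends, $\zeta$ is at bounded Hausdorff distance from a subsegment of $\gamma$. The bounds depend only on $\delta$, $g$ and the size of the neighborhood.

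\smallskip\noindent
(d) {\em Random walks} (\cite{Ma10}, \cite{Ma12}). Fix $o\in\T$ with $\Upsilon o\in\mc D$, and put $p_t=f_t\Upsilon o$. For all $t$, $r$ and $y\in\mc C$ we have
\[
\mb P\bigl[(p_t|y)_{p_0}\ge r\bigr]\le Ce^{-cr},\qquad\mb P\bigl[d(p_0,p_t)\le c_1t\bigr]\le Ce^{-ct},
\]
where $c_1>0$ and $(\cdot|\cdot)$ is the Gromov product. Moreover, $d(\mc D,p_t)\to\infty$ in probability.

\subsection{Words which backtrack in homology}
Choose a pseudo-Anosov mapping class $u$ whose action on $H$ has a real eigenvalue $\tau>1$. Let $\theta$ be the Dehn twist about a separating curve, and put $v=\theta u^{-1}\theta^{-1}$. Then $v$ and $u^{-1}$ act in the same way on $H$. Hence there is a unit vector $a\in H$ with
\begin{equation}\label{hump}
|(u^{-k})^*a|=|(v^k)^*a|=\tau^{-k}\qquad\text{for all }k\ge0 .
\end{equation}

On the other hand, the repelling lamination of $u$ differs from the attracting lamination of $v$, which is its image under $\theta$. The Teichm\"uller geodesic $\zeta$ joining these two laminations is asymptotic to the axes of $u$ and $v$. So $\zeta$ stays in a thick part of $\T$, and the points $u^{-k}o$ and $v^ko$, $k\ge0$, lie within bounded distance of $\zeta$.

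Write $u$ and $v$ as words in the support of $\mu$, and put $W_k=u^{2k}v^{2k}$. We say that $W_k$ {\em occurs at time $t$} if it is spelled by the increments $s_{t+1},\dots,s_{t'}$, where $t'=t+|W_k|\le n$.

\begin{dfn}
An occurrence of $W_k$ at time $t$ is {\em good} if the following holds.
\begin{enumerate}
\item The Gromov products $(p_0|p_{t'})_{p_t}$ and $(p_n|p_t)_{p_{t'}}$ are at most $c_2k$. Here $c_2$ is a tenth of the translation length of $u$ on $\mc C$.
\item We have $d(p_s,p_t)\ge c_1(t-s)$ for all $s\le t-k$, and $d(p_s,p_{t'})\ge c_1(s-t')$ for all $s\ge t'+k$.
\end{enumerate}
\end{dfn}

Given that $W_k$ occurs at time $t$, these are conditions on the other increments. So by (d), an occurrence fails to be good with conditional probability at most $Ce^{-ck}$.

Let $\gamma=[o,f_no]$. Consider a good occurrence with $k$ large, and put $q=f_tu^{2k}$. By condition (1) and hyperbolicity, $\Upsilon\gamma$ passes uniformly close to the image under $\Upsilon$ of the part of $q\zeta$ between $qu^{-3k/2}o$ and $qv^{3k/2}o$ (with the exponents rounded). By (c), we obtain a subsegment $I\subset\gamma$ with the following properties.
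\begin{itemize}
\item $I\subset\T_\delta$, for a number $\delta$ which depends only on $u$, $v$ and $o$.
\item $I$ contains points $Z^-<Z^0<Z^+$ within distance $C$ of $qu^{-k}o$, $qo$ and $qv^ko$, respectively. They are at distance at least $ck$ from each other and from the endpoints of $I$.
\item $\Upsilon I$ lies within distance $Ck$ of $p_t$.
\end{itemize}

\subsection{The size of the thin part}

\begin{pro}\label{ends}
For every $\ep>0$ and all large $n$, the following holds with probability at least $1-\ep$. Theorem \ref{model} applies to $f_n$ and to points $Y<X<X'<Y'$ on $\gamma$ such that $Y,X$ are within distance $K$ of $o$, and $X',Y'$ are within distance $K$ of $f_no$. Moreover, $\mc R(M_n)\le Kn$.
\end{pro}

\begin{proof}
Let $h$ be the constant of Theorem \ref{model} for a sufficiently small $\delta$ as above. Fix $k$ so large that the segment $I$ of a good occurrence is longer than $h$, and that the conditional probability of not being good is much smaller than $\ep$.

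Consider the times $t\in[t_0,2t_0]$ which are multiples of $|W_k|$. The word $W_k$ occurs at these times independently and with a fixed positive probability. Hence for large $t_0$, the number of occurrences is at least half of its mean with high probability. By (d), for large $t_0$ only a small expected proportion of the occurrences have $d(\mc D,p_t)$ below a prescribed constant. Thus we can choose $t_0$, independently of $n$, such that with probability at least $1-\ep/3$ there is a good occurrence for which $\Upsilon I$ is far from $\mc D$.

Choose $Y<X$ in $I$ at distance $h$. The quasi-geodesic $\Upsilon\gamma$ starts in the quasi-convex set $\mc D$, and $\Upsilon Y$ is far from $\mc D$. So a shortest path from $\Upsilon X$ to $\mc D$ passes uniformly close to $\Upsilon Y$. This gives \eqref{relative}. The points $X'$ and $Y'$ are found by the same argument for the reversed walk, which has the same law. By (d), $d(\Upsilon Y,\Upsilon Y')\ge h$ with probability tending to one. This proves the first assertion.

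The points $X$ and $f_n^{-1}X'$ lie in a compact subset of $\T$ which does not depend on $n$. Hence the injectivity radius of the model metric is at least $1/K$ outside $Q_0$. Since $\vol(M_n)\le Cn$, there are at most $Cn$ tubes in $M_n$. A tube whose core has length $\ell$ has radius at most $\log(C/\ell)$. So the tubes with $\ell\ge1/K$ contribute at most $Kn$ to $\mc R(M_n)$.

Every shorter core is a loop in $Q_0$ of length at most $2\ell$ for the model metric. It therefore determines a primitive closed geodesic in $Q(Y,Y')$ of length at most $2\ell$. Distinct tubes determine distinct geodesics, because the inclusion of $Q_0$ into $Q(Y,Y')$ is a homotopy equivalence. The marking distance between $Y$ and $Y'$ is at most $Cn+K$. Now (b) gives $\sum\log(C/\ell)\le Kn$ for these tubes as well.
\end{proof}

\subsection{Test forms}
Let $C_1$ be a large constant, and call a time $t\in[n/3,2n/3]$ {\em admissible for $k$} if it is a multiple of $\lceil C_1k\rceil$. By condition (2), we can choose $C_1$ so that the segments $I$ of good occurrences of $W_k$ at distinct admissible times are disjoint. By the same condition, for $k\le\log n$ their images under $\Upsilon$ are at distance at least $cn$ from $p_0$ and $p_n$.

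\begin{lem}\label{test}
Let $n$ be large. Suppose that $M_n$ is a rational homology sphere and that the first conclusion of Proposition \ref{ends} holds. Suppose that there are $j$ good occurrences of $W_k$ at admissible times, where $C\le k\le\log n$. Then
\[
\lambda_j^*(M_n)\le C\tau^{-2k}.
\]
\end{lem}

\begin{proof}
By the min-max principle \cite{Do}, it suffices to find a $j$-dimensional space of exact two-forms $\omega$ such that $\|\omega\|^2\le C\tau^{-2k}\|\beta\|^2$ for every primitive $\beta$ of $\omega$. This condition is invariant under bilipschitz changes of the metric, up to the value of $C$. So we may use the model metric.

Apply (a) to the $3j$ points $Z_i^-<Z_i^0<Z_i^+$ given by the occurrences. We obtain product regions $V_i^-<V_i^0<V_i^+$. They are far from the boundary of the convex core, and so they lie in $Q_0$. Let $U_i\simeq\Sigma\times[0,1]$ be the part of $Q_0$ which reaches from the bottom of $V_i^-$ to the top of $V_i^+$. The sets $U_i$ are disjoint.

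Let $q_i$ be the mapping class $q$ of the $i$-th occurrence, and let $a_i\in H^1(U_i;\mb R)=H$ be the class with $q_i^*a_i=a$. The regions $V_i^-$, $V_i^0$, $V_i^+$ are uniformly bilipschitz to the product of an interval with $q_iu^{-k}o$, $q_io$, $q_iv^ko$, respectively. By \eqref{hump}, the class $a_i$ has representatives of norm at most $C\tau^{-k}$ on $V_i^-$ and on $V_i^+$. On the other hand, every representative on $V_i^0$ has norm at least $c$.

Extend the small representatives to a closed form on $U_i$ in the class $a_i$. Cut it off inside $V_i^-$ and $V_i^+$ with a function of bounded derivative. We obtain a one-form $\alpha_i$ supported in $U_i$ with $\|d\alpha_i\|\le C\tau^{-k}$.

Let $\omega=\sum_i\xi_i\,d\alpha_i$ with $\xi_i\in\mb R$, and let $d\beta=\omega$. The form $\beta-\sum_i\xi_i\alpha_i$ is closed, and hence exact because $H^1(M_n;\mb R)=0$. So the restriction of $\beta$ to $V_i^0$ is closed and represents $\xi_ia_i$. Thus
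\[
\|\beta\|^2\ge c\sum_i\xi_i^2,\qquad\|\omega\|^2\le C\tau^{-2k}\sum_i\xi_i^2 .
\]
The first inequality also shows that the forms $d\alpha_i$ are linearly independent. The lemma follows.
\end{proof}

\subsection{The proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
Assume that the conclusions of Propositions \ref{layered} and \ref{ends} hold. Then $T_n$ has at most $Cn$ tetrahedra, $\val(T_n)\le C$ and $\mc R(M_n)\le Kn$. For $1\le j\le n$ put $i=\lceil j/6\rceil$. Theorem \ref{comparison} gives
\[
\lambda_j^*(M_n)\ge\lambda_{6i-5}^*(M_n)\ge K^{-1}(i/n)^6\,\nu_i(T_n)\ge K^{-1}(j/n)^C .
\]

For the upper bound, note that the number of occurrences of $W_k$ at admissible times is binomially distributed. Its mean $m_k$ is at least $4ne^{-C_2k}$ for some constant $C_2\ge1$. Consider the integers $k$ with $k_0\le k\le(\log n)/2C_2$, for which $m_k\ge\sqrt n$.

By Chebyshev's inequality, the probability that there are fewer than $m_k/2$ occurrences is at most $4/\sqrt n$. By Markov's inequality, the probability that more than $m_k/4$ of them are not good is at most $Ce^{-ck}$. Choose $k_0$ large, depending on $\ep$. Then with probability at least $1-\ep$ there are at least $ne^{-C_2k}$ good occurrences for every $k$ in this range.

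If $j\le ne^{-2C_2k_0}$, apply Lemma \ref{test} with $k=\lfloor\log(n/j)/2C_2\rfloor$. This gives $\lambda_j^*(M_n)\le C(j/n)^c$.

For the remaining $j$ it suffices to show that $\lambda_n^*(M_n)\le K$. The product regions for $k=k_0$ contain at least $n/K$ disjoint balls of a fixed radius. Fix a space of compactly supported exact two-forms of dimension at least $K$ on such a ball. The sum of its copies in all the balls has dimension at least $n$, and the min-max principle gives the desired bound.

The total error probability is at most $3\ep$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{few}]
Assume the lower bound of Theorem \ref{main}. For small $\eta$, the number $m$ of eigenvalues which do not exceed $\eta$ is at most $n(K\eta)^{1/C}$. Their contribution to the sum is at most
\[
\sum_{j\le m}\bigl(\log K+C\log(n/j)\bigr)\le m\bigl(\log K+C+C\log(n/m)\bigr).
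\]
This is at most $\ep n$ if $\eta$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonuniversal}]
Start from any symmetric measure $\mu_0$ whose support is a finite generating set. For an integer $L\ge1$, let $\mu$ be the sum of $\mu_0/2$ and of masses $1/8$ at each of $u^{\pm L}$ and $v^{\pm L}$.

Repeat the above construction with $u^L$ and $v^L$ in place of $u$ and $v$, each of them regarded as a word of length one. This replaces $\tau$ by $\tau^L$. The probability that $W_k$ occurs at a given time is now at least $8^{-4k}$, independently of $L$.

Put $k=\lfloor\log n/(8\log8)\rfloor$. The expected number of occurrences at admissible times is at least $c\sqrt n/\log n$. So with probability tending to one there is a good occurrence. By Propositions \ref{layered} and \ref{ends} and Lemma \ref{test}, with probability tending to one,
\[
\lambda_1^*(M_n)\le C\tau^{-2Lk}\le C\,n^{-L\log\tau/(4\log8)},
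\]
where $C$ depends on $\mu$ but not on $n$. It remains to choose $L$ with $L\log\tau>4A\log8$.
\end{proof}

\end{document}
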